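\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\Mx}{\mathsf{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\OP}{O_{\P}(1)}
\DeclareMathOperator{\re}{Re}
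\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Maximum of the Characteristic Polynomial]{Tightness for the Maximum of the Characteristic Polynomial of Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximum of the centered log-characteristic polynomial of a Wigner matrix over any bulk interval is $\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$ up to a tight error. This establishes the Fyodorov-Hiary-Keating prediction in the bulk at the level of tightness, for both symmetry classes and without any regularity of the entries. The same expansion holds for the largest deviation of a bulk eigenvalue from its typical location.

The proof couples Dyson Brownian motion with a deformed circular flow, and controls their difference by the stochastic advection equation of \cite{Bou,Wang}. A quantitative Green function comparison then carries the result from the Gaussian ensembles to general entries.
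\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview and main results}
The maximum of the characteristic polynomial is a basic extreme value problem in random matrix theory. Its asymptotics were predicted by Fyodorov, Hiary and Keating \cite{FHK} for the CUE, and by Fyodorov and Simm \cite{FS} for the GUE. For circular ensembles, the leading order \cite{ABB}, the second order \cite{PZ1}, tightness \cite{CMN} and convergence in law \cite{PZ2} have all been proved (see also \cite{LNPZ}).

Less is known for Hermitian matrices. The leading order for the GUE was obtained in \cite{LP,CFLW}. Bourgade, Lopatto and Zeitouni \cite{BLZ} obtained it for all Wigner matrices. For Gaussian divisible matrices they also showed that the maximum agrees with that of the Gaussian ensemble up to a tight error. Augeri and Zeitouni \cite{AZ} found the second order term of the real part for Jacobi matrices, which include the Gaussian $\beta$-ensembles. To our knowledge, tightness has remained open even for the GOE and the GUE, and the second order term has remained open for general Wigner matrices, such as random sign matrices. In this paper we settle both questions in the bulk.

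Let $H=(h_{ab})$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix whose entries are independent for $a\le b$ and satisfy
\begin{equation}\label{e.A1}
h_{ab}=N^{-1/2}q_{ab},\qquad \E q_{ab}=0,\qquad \E|q_{ab}|^2=1\ \text{ if } a<b.
\end{equation}
For $\beta=2$, the real and imaginary parts of each off-diagonal $q_{ab}$ are independent with variance $1/2$. The laws may depend on $a,b$ and $N$, provided that for fixed constants $C_p$
\begin{equation}\label{e.A2}
\E|q_{ab}|^p\le C_p\qquad\text{for all } p\ge1,\ a\le b.
\end{equation}
We call such an $H$ a Wigner matrix, and denote its eigenvalues by $\lambda_1\le\dots\le\lambda_N$. Let $\rho(u)=\frac1{2\pi}\sqrt{(4-u^2)_+}$, let $F$ be its distribution function, and define $\gamma_i$ by $F(\gamma_i)=i/N$. We set
$$\n_H(u):=NF(u)-\#\{i:\lambda_i\le u\},\qquad \mm_N:=\sqrt{\frac2\beta}\left(\log N-\frac34\log\log N\right).$$

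\begin{theorem}\label{t.main}
Let $H$ be Wigner matrices satisfying \eqref{e.A1} and \eqref{e.A2}, and let $I\subset(-2,2)$ be a compact interval of positive length. As $N\to\infty$, each of the sequences
$$\sup_{E\in I}\left(\log|\det(H-E)|-N\Big(\frac{E^2}4-\frac12\Big)\right)-\mm_N,\qquad \pi\sup_I\n_H-\mm_N,\qquad \pi\sup_I(-\n_H)-\mm_N$$
is tight.
\end{theorem}

The last two sequences determine the rigidity of the bulk spectrum up to a bounded number of mean spacings.

\begin{corollary}\label{c.rigidity}
Under the same assumptions, the sequence
$$\max_{k:\,\gamma_k\in I}\ \pi\rho(\gamma_k)N|\lambda_k-\gamma_k|-\mm_N$$
is tight. This remains true with $|\lambda_k-\gamma_k|$ replaced by $\lambda_k-\gamma_k$ or by $\gamma_k-\lambda_k$.
\end{corollary}

Our starting point is the scheme that Wang \cite{Wang} used for the rate of convergence at the edge of sample covariance matrices, following Bourgade \cite{Bou}. Two particle systems are driven by the same noise, as in \cite{BEYY,LSY}. A weighted Stieltjes transform of their difference is followed along the characteristics of an advection equation. The resulting estimate is combined with a Green function comparison whose error is explicit in the fourth moments. In \cite{Wang} this observable tolerates a drift that is absent from the usual Dyson Brownian motion. We use that flexibility to couple two different ensembles, one on the line and one on the circle.

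The proof has the three steps of the dynamical approach \cite{ESY}. (i) The a priori input is rigidity. (ii) We change variables in the circular ensemble, in the spirit of \cite{BFG,Shc}, so that it has the semicircle density in a window. Its Langevin dynamics then differs from Dyson Brownian motion by a smooth drift of order $1/N$, which only adds a holomorphic source to the advection equation. To pass to individual particles we use the maximum principle of \cite{Bou}, in an $\ell^p$ form with a barrier, which needs the equations only inside the window. This transfers the theorem of Chhaibi, Madaule and Najnudel \cite{CMN} to the GOE and GUE. (iii) For general entries the flow can only run for a time $N^{-c}$, and so it remembers the initial field on scales above $N^{-c}$. We couple that part of the field to the Gaussian one before starting the flow. The use of the observable for characteristic polynomials, and the comparison of smoothed maxima, are taken from \cite{BLZ,LLM}.

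\begin{remark}
The conjecture of \cite{FS} also describes a limit law, and its maximum runs up to the spectral edges. We prove neither of these refinements.
\end{remark}

Section \ref{s.prelim} collects the known inputs and constructs the two flows. Section \ref{s.advection} proves the relaxation estimate. Section \ref{s.Gaussian} treats the Gaussian ensembles, and Section \ref{s.Wigner} treats general Wigner matrices.

\subsection{Notations}
The constants $c,C>0$ do not depend on $N$, which is always large. An event holds with overwhelming probability (w.o.p.) if its probability is at least $1-N^{-D}$ for every fixed $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if, for every $\ep>0$, $|X|\le N^\ep Y$ w.o.p. The symbol $\OP$ denotes a tight sequence.

Let $G(z)=(H-z)^{-1}$, and let $m(z)$ be the Stieltjes transform of $\rho$, so that $z=-m-1/m$ and $|m|<1$. We write $H^{\rm G}$ for the GOE or GUE with the normalization \eqref{e.A1}. For $\im z>0$ define
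$$L_H(z):=\sum_i\log(\lambda_i-z)-N\int\log(u-z)\rho(u)\,\dd u=\int\frac{\n_H(u)}{u-z}\,\dd u.$$
Values on $\R$ are limits from above, and the particles themselves are omitted from suprema over real intervals. Then $\im L_H=\pi\n_H$, and the three suprema in Theorem \ref{t.main} are $\sup_I\re\sigma L_H$ for $\sigma=1,-\ii,\ii$. We fix one of these values of $\sigma$ throughout. We also put
$$\eta_*:=N^{-1-\kappa},$$
where the constant $\kappa\in(0,1/100]$ is chosen in Section \ref{s.Wigner}.

\section{Preliminaries}\label{s.prelim}
\subsection{Local law and rigidity}
We use the following standard estimates for Wigner matrices \cite{EYY,KY,HKR,BGK}, in which the variances of the diagonal entries play no role. We have $\|H\|\le3$ w.o.p., and
\begin{equation}\label{e.rig}
\sup_\R|\n_H|\prec1,\qquad \sup_{|E|\le2}\max_{a,b}|G_{ab}(E+\ii\eta_*)|\prec N^\kappa .
\end{equation}
For deterministic unit vectors $v,v'$ and $N^{-1/10}\le\eta\le1$, we have
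\begin{equation}\label{e.iso}
|\langle v,G(z)v'\rangle-m(z)\langle v,v'\rangle|\prec N^{-1/2}\eta^{-C}
\end{equation}
simultaneously for all $|z|\le10$ such that $\im z\ge\eta$ or $|z|\ge7/2$.

Macroscopic fluctuations must be controlled without the factor $N^\ep$. For this we use the norm
$$\|\n\|_*:=\sup\Big\{\Big|\int\n g\Big|:\ g\in C_c^\infty([-4,4]),\ \|g\|_{C^{s_0}}\le1\Big\},$$
where $s_0$ is a large fixed integer. The Gaussian ensembles satisfy $\E|\tr G(z)-Nm(z)|\le C|\im z|^{-C}$ for $|z|\le10$ (see \cite{PS}). By the Helffer-Sj\"ostrand formula this gives
\begin{equation}\label{e.Gnorm}
\E\|\n_{H^{\rm G}}\|_*\le C.
\end{equation}

\subsection{Circular ensembles}
The C$\beta$E with $M$ particles has density proportional to $\prod_{j<k}|e^{\ii\theta_j}-e^{\ii\theta_k}|^\beta$. With principal logarithms, set
$$\log X(\theta):=\sum_{j=1}^M\log\big(1-e^{\ii(\theta-\theta_j)}\big).$$
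The fine information about maxima comes entirely from the following result.

\begin{theorem}[Chhaibi, Madaule and Najnudel \cite{CMN}]\label{t.CMN}
For $\sigma\in\{1,\ii,-\ii\}$, the sequence $\sup_\theta\re\sigma\log X(\theta)-\mm_M$ is tight.
\end{theorem}

We also need two classical bounds for $\beta=1,2$ (see \cite{Meh} and \cite{KS}). For $k\ge1$ and fixed $s\in\R$,
\begin{equation}\label{e.circ}
\E\Big|\sum_je^{\ii k\theta_j}\Big|^2\le Ck,\qquad \E e^{s\im\log X(\theta)}\le C_sM^{C_s}.
\end{equation}

\subsection{Dyson Brownian motion in a window}
A \emph{window} is given by fixed numbers $E_0$ and $w>0$ with $|E_0|+20w<2$. Constants may depend on the window. Put
$$I_k:=[E_0-kw,E_0+kw],\qquad \D_k:=\{|z-E_0|<kw\},\qquad J_k:=\{i:\gamma_i\in I_k\}.$$
The density $\rho$ extends holomorphically to $\D_{20}$, where it has positive real part. Fix smooth cutoffs $0\le\chi_1,\chi\le1$ such that $\chi_1=1$ on $I_6$ with support in $I_7$, and $\chi=1$ on $I_9$ with support in $I_{10}$. Set
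$$b(E):=\pv\int\frac{\chi(u)\rho(u)}{E-u}\,\dd u .$$
Let $B_i$ be independent standard Brownian motions, independent of all initial data.

\begin{definition}\label{d.flow}
Let $x=(x_i(t))_{0\le t\le1}$ be a continuous adapted process, indexed by an interval of integers containing $J_{11}$. Suppose that for $t>0$ the $x_i$ are semimartingales and $x_i<x_{i+1}$. We call $x$ a \emph{window flow} if there are adapted holomorphic functions $r_t=r^x_t$ on $\D_8$, continuous in $t$, with the following properties.
\begin{enumerate}
\item[(a)] $\sup_t\max_{i\in J_{11}}|x_i(t)-\gamma_i|\prec N^{-1}$ and $\sup_t\sup_{\D_8}|r_t|\prec1$.
\item[(b)] For $i\in J_{11}$, whenever $x_i\in\D_8$,
\begin{equation}\label{e.flow}
\dd x_i=\sqrt{\frac2{\beta N}}\,\dd B_i+\Bigg(\frac1N\sum_{j\ne i}\frac{\chi(x_j)}{x_i-x_j}-b(x_i)+\frac{r_t(x_i)}N\Bigg)\dd t.
\end{equation}
\end{enumerate}
\end{definition}

For an ordered configuration $x$ we define the discrepancy on $I_{10}$ and the local field by
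$$\n^x(u):=NF(u)-\max\{i:x_i\le u\},\qquad \cL^x(z):=\int\frac{\chi_1(u)\n^x(u)}{u-z}\,\dd u .$$
If $\nu^x:=\sum_i\delta_{x_i}-N\rho(u)\,\dd u$, then $\nu^x(\phi)=\int\n^x\phi'$ for $\phi$ supported in $I_{10}$. When $x$ is the spectrum of $H$ and $\|H\|\le3$, we have
\begin{equation}\label{e.localglobal}
|L_H(z)-\cL^x(z)|\le C\|\n_H\|_*\qquad\text{for } z\in\D_5,\ \im z\ge0 .
\end{equation}

The first example of a window flow is Dyson Brownian motion
\begin{equation}\label{e.DBM}
\dd x_i=\sqrt{\frac2{\beta N}}\,\dd B_i+\Bigg(\frac1N\sum_{j\ne i}\frac1{x_i-x_j}-\frac{x_i}2\Bigg)\dd t,\qquad1\le i\le N,
\end{equation}
started from the spectrum of a Wigner matrix $H$. It has a unique strong solution, with no collision for $t>0$. It is distributed as the spectrum of the matrix Ornstein-Uhlenbeck process, whose value at time $t$ has the law of $e^{-t/2}H+\sqrt{1-e^{-t}}H^{\rm G}$ with $H^{\rm G}$ independent of $H$ (see \cite[Section 4.3]{AGZ}). Since $\pv\int\rho(u)(E-u)^{-1}\dd u=E/2$, equation \eqref{e.flow} holds with
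$$r_t(z)=\nu^x_t\Big(\frac{1-\chi}{z-\cdot}\Big).$$
Property (a) follows from \eqref{e.rig}, Weyl's inequality and a net in time. Moreover, w.o.p. for all $t$,
\begin{equation}\label{e.rbound}
\sup_{\D_8}|r_t|\le C(1+\|\n^x_t\|_*).
\end{equation}

The second example is built from the C$\beta$E with $M:=|J_{13}|$ particles. Choose a smooth $26w$-periodic function $\tilde\rho\ge c$, with derivatives bounded uniformly in $N$, such that $\tilde\rho=\rho$ on $I_{12}$ and $\int_{I_{13}}\tilde\rho=M/N$. Let $\tilde F$ be its primitive that equals $F$ on $I_{12}$, and put
$$\Theta:=2\pi\frac NM\tilde F,\qquad\text{so that}\qquad\Theta(u+26w)=\Theta(u)+2\pi .$$
We consider increasing sequences $(y_i)_{i\in\Z}$ with $y_{i+M}=y_i+26w$, evolving for $i\in J_{13}$ by
\begin{equation}\label{e.circflow}
\dd y_i=\sqrt{\frac2{\beta N}}\,\dd B_i+\frac1N\Bigg(\sum_{j\in J_{13}\setminus\{i\}}\frac{\Theta'(y_i)}2\cot\frac{\Theta(y_i)-\Theta(y_j)}2+\frac{\Theta''(y_i)}{\beta\,\Theta'(y_i)}\Bigg)\dd t .
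\end{equation}
The drift differs from that of Dyson Brownian motion on a circle by a smooth periodic function. By \cite{CL} and Girsanov's theorem, there is a unique strong solution and it has no collision. Equation \eqref{e.circflow} is the Langevin dynamics for the pullback of the C$\beta$E by $\Theta$, and we start it from this invariant law. Thus at every time the angles $\Theta(y_i(t))$, $i\in J_{13}$, form a C$\beta$E. We denote the corresponding field by $\log X_t$.

The function $\n^y(u)=N\tilde F(u)-\max\{i:y_i\le u\}$ is periodic on $\R$, and a shift of the labels changes it by an integer. We choose the initial labels so that
$$A_t:=\int_{I_{13}}\frac{\n^y_t}{\tilde\rho}\qquad\text{satisfies}\qquad|A_0|\le C .$$
We call the resulting process the \emph{circular flow} of the window.

\begin{lemma}\label{l.circular}
The circular flow is a window flow. It satisfies \eqref{e.rbound} and $\sup_{t\le1}\E\|\n_t^y\|_*\le C$. For $E\in I_5$ different from all particles,
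\begin{equation}\label{e.circfield}
|\cL^y_t(E)-\log X_t(\Theta(E))|\le C\|\n^y_t\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar\n_t$ be the mean of $\n^y_t$ over a period with respect to $\dd\Theta$. Comparing slopes, jumps and means, we find
\begin{equation}\label{e.imX}
\im\log X_t(\Theta(u))=\pi(\n^y_t(u)-\bar\n_t).
\end{equation}
If $g$ is smooth and periodic and $\Phi'=g$, then $\int_{I_{13}}\n_t^yg$ and $\sum_{i\in J_{13}}\Phi(y_i(t))$ differ by a constant. The interaction contributes
\begin{equation}\label{e.symm}
\frac1{2N}\sum_{i<j}\big((g\Theta')(y_i)-(g\Theta')(y_j)\big)\cot\frac{\Theta(y_i)-\Theta(y_j)}2
\end{equation}
to the drift of this sum. For $g=1/\tilde\rho$ this vanishes. Hence $A_t$ has bounded drift and bounded quadratic variation, and $\sup_{t\le1}|A_t|$ has bounded moments. The first bound in \eqref{e.circ} controls the Fourier coefficients of \eqref{e.imX}, and the bound on $A_t$ then controls $\bar\n_t$. This gives $\E\|\n^y_t\|_*\le C$.

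The second bound in \eqref{e.circ} shows that \eqref{e.imX} is $O_\prec(1)$ for fixed $t$ and $u$. The function $\n^y_t$ has slope $O(N)$ and only downward jumps. So the bound is uniform in $u$, and the bound on $A_t$ gives $\sup_u|\n^y_t(u)|\prec1$. For the same reason, $\n^y_t(u)$ lies, up to $O(1)$, between its smooth averages over the two adjacent intervals of length $1/N$. By \eqref{e.symm}, these averages have polynomially bounded drift and quadratic variation. A net in time therefore gives $\sup_{t,u}|\n^y_t(u)|\prec1$, which is the rigidity in (a).

The function $\Theta$ is holomorphic on $\D_{12}$ with $\re\Theta'>0$. Consequently
$$K(z,u):=\frac{\Theta'(z)}2\cot\frac{\Theta(z)-\Theta(u)}2-\frac{\chi(u)}{z-u},\qquad z\in\D_8,\ u\in I_{13},$$
is holomorphic in $z$ and extends to a smooth periodic function of $u$, with uniform bounds. The cotangent has principal value zero against $\dd\Theta(u)$, so $\int_{I_{13}}K(E,\cdot)\tilde\rho=-b(E)$. Thus \eqref{e.flow} holds with
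$$r_t(z)=\int_{I_{13}}\n^y_t(u)\,\partial_uK(z,u)\,\dd u-K(z,z)+\frac{\Theta''(z)}{\beta\,\Theta'(z)} .$$
This proves (b), the rest of (a), and \eqref{e.rbound}.

The imaginary part of \eqref{e.circfield} follows from \eqref{e.imX}. For the real part, integration by parts gives
$$\re\log X_t(\Theta(E))=\pv\int_{I_{13}}\n^y_t(u)\,\frac{\Theta'(u)}2\cot\frac{\Theta(u)-\Theta(E)}2\,\dd u .$$
This kernel differs from $\chi_1(u)/(u-E)$ by a smooth periodic function, uniformly for $E\in I_5$.
\end{proof}

\subsection{Regularization of the maximum}
We will work slightly above the real axis, with
$$\Mx^x(I):=\sup_{E\in I}\re\sigma\cL^x(E+\ii\eta_*),\qquad \Mx_H(I):=\sup_{E\in I}\re\sigma L_H(E+\ii\eta_*).$$

\begin{lemma}\label{l.reg}
Fix $0<k<k'\le5$, and suppose that $\sup_{I_{10}}|\n^x|\le N^{\kappa/4}$. Then
$$\Mx^x(I_k)\le\max\Big(0,\sup_{I_{k'}}\re\sigma\cL^x\Big)+1,\qquad \sup_{I_k}\re\sigma\cL^x\le\Mx^x(I_{k'})+1 .$$
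\end{lemma}

\begin{proof}
The function $\cL^x$ is the Poisson integral of its boundary values, which have $L^2$ norm $O(N^{\kappa/4})$. The Poisson kernel at $E+\ii\eta_*$, $E\in I_k$, has $L^2$ norm $O(\eta_*)$ outside $I_{k'}$. This gives the first inequality.

For the second one with $\sigma=1$, write
$$\re\cL^x(z)=\sum_i\chi_1(x_i)\log|x_i-z|-N\int\chi_1\rho\log|u-z|\,\dd u-\int\n^x\chi_1'\log|u-z|\,\dd u .$$
When $z$ moves from $E$ to $E+\ii\eta_*$, the first term increases and the others change by $o(1)$.

For $\sigma=-\ii$, put $\delta=N^{-1-\kappa/2}$. On $[E-2\delta,E]$ we have $\n^x\ge\n^x(E)-2N\delta$. The Poisson kernel at $E-\delta+\ii\eta_*$ has mass $O(N^{-\kappa/2})$ outside this interval. Hence $\im\cL^x(E-\delta+\ii\eta_*)\ge\pi\n^x(E)-o(1)$. For $\sigma=\ii$ we use $[E,E+2\delta]$ in the same way.
\end{proof}

\section{Stochastic Advection Equation for Two Coupled Flows}\label{s.advection}
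\subsection{Stochastic advection equation}
In this section $x$ and $y$ are two window flows in the same window, driven by the same $B_i$. Their initial data may be dependent. Put $\n_t:=\n^x_t-\n^y_t$ and consider the observable
\begin{equation}\label{e.obs}
f_t(z):=\cL^x_t(z)-\cL^y_t(z)=\sum_i\int_{y_i(t)}^{x_i(t)}\frac{\chi_1(u)}{u-z}\,\dd u .
\end{equation}
It is a localized and integrated form of the observable in \cite{Bou,Wang}.

Fix a small $\ep>0$. Let $\tau$ be the first time at which one of $N|x_i-\gamma_i|$, $N|y_i-\gamma_i|$ ($i\in J_{11}$), $\sup|r_t^x|$ and $\sup|r_t^y|$ reaches $N^\ep$. W.o.p. this does not happen on $[0,1]$. All computations below are made before $\tau$, when $|\n^x_t|+|\n^y_t|\le CN^\ep$ on $I_{10}$.

\begin{lemma}\label{l.dynamics}
For $z\in\D_5$ with $\eta=\im z>0$, we have
\begin{multline}\label{e.advection}
\dd f_t(z)=\Big(\ii\pi\rho(z)\,\partial_zf_t(z)+S_t(z)+O(N^{-1+2\ep}\eta^{-4})\Big)\dd t\\
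+\sqrt{\frac2{\beta N}}\sum_i\Big(\frac{\chi_1(x_i)}{x_i-z}-\frac{\chi_1(y_i)}{y_i-z}\Big)\dd B_i .
\end{multline}
The source $S_t$ is holomorphic on the whole disc $\D_5$ and continuous in $t$. It has the form
\begin{equation}\label{e.source}
S_t(z)=\int\n_tk_z+R_t(z),\qquad |R_t(z)|\le C\sup_{\D_8}\big(|r^x_t|+|r^y_t|\big),
\end{equation}
where the deterministic functions $k_z$ are supported in $I_{10}$ and have all derivatives bounded uniformly in $z$.
\end{lemma}

\begin{proof}
Let $g$ be smooth and supported in $I_7$, and let $\Phi'=g$. Up to a constant, $\int\n^x_tg$ equals $\sum_{i\in J_8}\Phi(x_i(t))$. Define the smooth kernel
$$K_g(u,v):=\frac{g(u)\chi(v)-g(v)\chi(u)}{u-v},\qquad K_g(u,u)=g'(u).$$
By It\^o's formula and symmetrization, the drift of $\int\n^x_tg$ is
$$\frac1{2N}\sum_{i,j}K_g(x_i,x_j)-\sum_i(gb)(x_i)+\frac1N\sum_i\Big(gr^x_t+\Big(\frac1\beta-\frac12\Big)g'\Big)(x_i).$$
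We substitute $\sum_i\delta_{x_i}=N\rho+\nu^x$ and use
$$\int K_g(u,v)\rho(v)\,\dd v=g(u)b(u)+\mathcal Ag(u),\qquad \mathcal Ag(u):=\chi(u)\,\pv\int\frac{g(v)\rho(v)}{v-u}\,\dd v .$$
The terms of order $N$ cancel. The term that is quadratic in $\nu^x$ equals $\frac1{2N}\iint\n^x(u)\n^x(v)\,\partial_u\partial_vK_g$. Therefore the drift is
$$\int\n^x_t\,(\mathcal Ag)'+\int gr^x_t\rho+\Big(\frac1\beta-\frac12\Big)\int g'\rho+O\big(N^{-1+2\ep}\|g\|_{C^3}\big).$$
The third term disappears when we subtract the same formula for $y$.

Now take $g=g_z:=\chi_1/(\cdot-z)$, so that $\|g\|_{C^3}\le C\eta^{-4}$. Let $A(u):=\pv\int\chi_1(v)\rho(v)(v-u)^{-1}\dd v$. This function is smooth on $\R$ and extends holomorphically to $\D_6$. In the upper half of that disc, $\int\chi_1(v)\rho(v)(v-z)^{-1}\dd v=A(z)+\ii\pi\rho(z)$. Partial fractions give
$$\mathcal Ag_z(u)=\chi(u)\left(\frac{A(z)-A(u)}{z-u}-\frac{\ii\pi\rho(z)}{u-z}\right).$$
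Hence $(\mathcal Ag_z)'=\ii\pi\rho(z)\partial_zg_z+k_z$, where
$$k_z(u):=\partial_u\Big(\chi(u)\frac{A(z)-A(u)}{z-u}\Big)+\ii\pi\rho(z)\Big(\frac{\chi(u)-\chi_1(u)}{(u-z)^2}-\frac{\chi'(u)}{u-z}\Big).$$
This is holomorphic in $z\in\D_5$ and smooth in $u$, with uniform bounds. Finally, let $R_t(z):=\int g_z(r_t^x-r_t^y)\rho$. Replacing the part $I_6$ of the contour by the lower half of $\partial\D_6$ continues $R_t$ to $\D_5$ and gives the bound in \eqref{e.source}.
\end{proof}

\subsection{The characteristics}
Let $z_t$ solve $\dot z_t=\ii\pi\rho(z_t)$ with $z_0=z$. Since $\re\rho$ is bounded below on $\D_5$, there are constants $t_0\in(0,1)$ and $c>0$ such that
\begin{equation}\label{e.char}
z_t\in\D_5,\qquad\im z_t\ge\im z+2ct\qquad\text{for all }z\in\D_4,\ 0\le t\le t_0 .
\end{equation}
Define
\begin{equation}\label{e.fbar}
\bar f_t(z):=f_0(z_t)+\int_0^tS_s(z_{t-s})\,\dd s,\qquad h_t(E):=\frac{\im\bar f_t(E)}{\pi\rho(E)} .
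\end{equation}
The function $\bar f_t$ is holomorphic on $\{z\in\D_4:\im z>-ct\}$. For $t\ge1/N$ it is bounded there by $CN^\ep\log N$. It solves $\partial_t\bar f_t=\ii\pi\rho\,\partial_z\bar f_t+S_t$. By Cauchy's estimates, for $z\in\D_{7/2}$ with $\im z\ge0$,
\begin{equation}\label{e.smooth}
|\partial_z^k\bar f_t(z)|\le N^{2\ep}t^{-k}\quad(k\le2),\qquad|\partial_t\bar f_t(z)|\le N^{2\ep}t^{-1}.
\end{equation}
For real $z$ the same bounds hold for $h_t$.

From now on we put $\ell:=N^{-1/5}$.

\begin{lemma}\label{l.meso}
Uniformly in $t\in[1/N,t_0]$, we have $\sup_{E\in I_3}|f_t(E+\ii\ell)-\bar f_t(E)|\prec\ell/t$.
\end{lemma}

\begin{proof}
Put $z=E+\ii\ell$, and apply Lemma \ref{l.dynamics} to $s\mapsto f_s(z_{t-s})$. The advection term cancels, and $\im z_{t-s}\ge\ell$. The martingale has quadratic variation $O(N^{-2+2\ep}\ell^{-4})$. Since $\ep$ is arbitrary, $f_t(z)-\bar f_t(z)\prec N^{-1}\ell^{-4}=\ell$. A net makes this uniform in $E$, and \eqref{e.smooth} allows us to replace $z$ by $E$ in $\bar f_t$.
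\end{proof}

\subsection{Quantitative relaxation in the window}
Lemma \ref{l.meso} identifies averages of $N(x_i-y_i)$ on the scale $\ell$. We now remove the averaging.

\begin{theorem}\label{t.relax}
Let $N^{-1/100}\le T\le t_0$ be deterministic. Then w.o.p.
$$\max_{i\in J_{3/2}}\big|N(x_i(T)-y_i(T))-h_T(\gamma_i)\big|\le N^{-1/15}.$$
\end{theorem}

\begin{proof}
We work at times $t\in[T/2,T]$ with $t<\tau$.

\emph{Step 1.} We first introduce a barrier. Let $0\le\psi\le1$ be smooth, equal to $1$ on $I_2$, and supported in the interior of $I_3$. Put
$$\tilde h_t:=\psi h_t+(1-\psi)N^{2\ep},\qquad u_i:=N(x_i-y_i)-\tilde h_t(y_i)\quad(i\in J_8),\qquad\Lambda:=N^{3\ep}T^{-2}.$$
By \eqref{e.smooth}, $\tilde h_t\ge h_t$ on $I_3$. The function $\tilde h_t$, its first two space derivatives and its time derivative are bounded by $\Lambda$. The barrier ensures that $u_i<0$ for $i\notin J_3$.

For $i,j\in J_8$ define the symmetric weights
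$$P_{ij}:=\frac1N\,\frac{\ell\,\chi_1(\gamma_i)\chi_1(\gamma_j)}{(\gamma_i-\gamma_j)^2+\ell^2}.$$
For $i\in J_3$, comparison with integrals gives
$$\sum_jP_{ij}=\pi\rho(\gamma_i)+O(\ell\log N),\qquad\sum_jP_{ij}|\gamma_i-\gamma_j|=O(\ell\log N).$$
By \eqref{e.obs}, rigidity and Lemma \ref{l.meso},
$$\sum_jP_{ij}N(x_j-y_j)=\im f_t(\gamma_i+\ii\ell)+O_\prec(N^{-1}\ell^{-2})=\pi\rho(\gamma_i)h_t(\gamma_i)+O_\prec(\ell/T).$$
It follows that $\sum_jP_{ij}u_j=\pi\rho(\gamma_i)(h_t-\tilde h_t)(\gamma_i)+O_\prec(\Lambda\ell)$. The first term is nonpositive. Thus $\theta_t:=\max_{i\in J_3}(\sum_jP_{ij}u_j)_+$ satisfies $\theta_t\prec\Lambda\ell$. It is also at most $CN^{2\ep}$ before $\tau$, so for every fixed $p$
\begin{equation}\label{e.theta}
\E[\theta_t^p;\,t<\tau]\le(\Lambda\sqrt\ell)^p .
\end{equation}

\emph{Step 2.} We compute the evolution of
$$W_t:=\sum_{i\in J_8}\varphi(u_i),\qquad\varphi(u):=u_+^p,$$
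for a fixed $p\ge3$. Write $\varphi_i':=\varphi'(u_i)$ and $\varphi_i'':=\varphi''(u_i)$. These are nonnegative, and they vanish for $i\notin J_3$. Let $Z(u):=u+\tilde h_t(u)/N$.

For $i\in J_3$, split the drift in \eqref{e.flow} as $\frac1N\sum_{j\in J_8\setminus\{i\}}(x_i-x_j)^{-1}+U_i^x$. The particles with $j\notin J_8$ are at distance at least $4w$ from $x_i$. Hence $U_i^y=O(1)$ and $U_i^x-U_i^y=O(N^{-1+\ep})$. It\^o's formula gives
$$\dd u_i=\Bigg(\sum_{j\in J_8\setminus\{i\}}\Big(\frac1{x_i-x_j}-\frac{Z'(y_i)}{y_i-y_j}\Big)+O(\Lambda)\Bigg)\dd t-\tilde h_t'(y_i)\sqrt{\frac2{\beta N}}\,\dd B_i .$$
The drift of $W_t$ is therefore at most
\begin{equation}\label{e.Wdrift}
\sum_{i>j}\Pi_{ij}+C\sum_i\Big(\Lambda\varphi_i'+\frac{\Lambda^2}N\varphi_i''\Big),\qquad
\Pi_{ij}:=\frac{\varphi_i'-\varphi_j'}{x_i-x_j}-\frac{Z'(y_i)\varphi_i'-Z'(y_j)\varphi_j'}{y_i-y_j}.
\end{equation}

\emph{Step 3.} We bound $\Pi_{ij}$ without any lower bound on the gaps. Fix $i>j$ and set
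$$\alpha:=x_i-x_j>0,\qquad\alpha':=y_i-y_j>0,\qquad\zeta:=\frac{Z(y_i)-Z(y_j)}{\alpha'}=1+O(\Lambda/N).$$
Then $u_i-u_j=N(\alpha-\zeta\alpha')$, and so
$$\frac1\alpha-\frac{Z'(y_i)}{\alpha'}=-\frac{u_i-u_j}{N\zeta\alpha\alpha'}+O\Big(\frac\Lambda{N\alpha'}\Big).$$
We also have $|Z'(y_i)-Z'(y_j)|\le\Lambda\alpha'/N$. Since $\varphi'$ is nondecreasing, we obtain
$$\Pi_{ij}\le-\frac{|\varphi_i'-\varphi_j'|}{N\alpha'}\Big(\frac{|u_i-u_j|}{\zeta\alpha}-C\Lambda\Big)+\frac\Lambda N\varphi_j' .$$
If $|u_i-u_j|\ge4C\Lambda\alpha$, the bracket is at least $|u_i-u_j|/(2\alpha)$. In the opposite case we have $\alpha'\ge\alpha/2$ and $|\varphi_i'-\varphi_j'|\le4C\Lambda\alpha(\varphi_i''+\varphi_j'')$. In both cases, with a larger $C$,
\begin{equation}\label{e.pair}
\Pi_{ij}\le-\frac{(\varphi_i'-\varphi_j')(u_i-u_j)}{2N\alpha\alpha'}+\frac{C\Lambda^2}N(\varphi_i''+\varphi_j'')+\frac\Lambda N\varphi_j' .
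\end{equation}

\emph{Step 4.} Rigidity gives $(N\alpha\alpha')^{-1}\ge cP_{ij}/\ell$. By the symmetry of $P$ and Step 1,
$$\sum_{i>j}P_{ij}(\varphi_i'-\varphi_j')(u_i-u_j)=\sum_i\varphi_i'\sum_jP_{ij}(u_i-u_j)\ge\sum_i\varphi_i'\,(cu_i-\theta_t).$$
Insert this and \eqref{e.pair} into \eqref{e.Wdrift}. By Young's inequality, the drift of $W_t$ is at most
$$\frac1\ell\sum_i\Big(-c\,u_i\varphi_i'+C(\theta_t+\Lambda\ell)\varphi_i'+C\Lambda^2\ell\,\varphi_i''\Big)\le-\frac c\ell W_t+\frac{C_pN}\ell\big(\theta_t+\Lambda\sqrt\ell\big)^p .$$
Before $\tau$, the martingale part has bounded integrands and $W_t\le N^{1+3p\ep}$. We apply It\^o's formula to $e^{ct/\ell}W_t$ between the times $T/2$ and $T\wedge\tau$, on the event $\tau>T/2$. Together with \eqref{e.theta} this yields
$$\E[W_T;\,\tau>T]\le N^{1+3p\ep}e^{-cT/(2\ell)}+C_pN(\Lambda\sqrt\ell)^p .$$
Since $p$ is arbitrary, Markov's inequality shows that w.o.p.
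$$\max_iu_i(T)\le N^\ep\Lambda\sqrt\ell\le N^{-2/25+4\ep}.$$
For $i\in J_{3/2}$ we have $\tilde h_T(y_i)=h_T(\gamma_i)+O(\Lambda N^{-1+\ep})$. Taking $\ep$ small proves the upper bound. Exchanging $x$ and $y$ changes the sign of $h_T$ and proves the lower bound.
\end{proof}

This precision is enough to compare the two fields below the mean spacing.

\begin{proposition}\label{p.field}
Let $T$ be as in Theorem \ref{t.relax}. W.o.p., for all $E\in I_1$,
\begin{equation}\label{e.field}
\cL^x_T\Big(E+\frac{h_T(E)}N+\ii\eta_*\Big)=\cL^y_T(E+\ii\eta_*)+\bar f_T(E)+O(N^{-1/20}).
\end{equation}
In particular, at time $T$, w.o.p.
\begin{equation}\label{e.maxcompare}
\Mx^y(I_{1/2})\le\Mx^x(I_1)+\sup_{I_1}|\bar f_T|+1,
\end{equation}
and the same holds with $x$ and $y$ exchanged.
\end{proposition}

\begin{proof}
We omit the time and write $s:=h_T(E)\prec1$. With $\eta_*$ replaced by $\ell$, equation \eqref{e.field} follows from Lemma \ref{l.meso} and the bound $|\partial_z\cL^x|\prec1/\ell$ at height $\ell$. It remains to estimate
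\begin{equation}\label{e.fine}
\int\Big((\chi_1\n^x)\big(u+\tfrac sN\big)-(\chi_1\n^y)(u)\Big)q(u-E)\,\dd u,\qquad q(v):=\frac1{v-\ii\eta_*}-\frac1{v-\ii\ell}.
\end{equation}
The kernel satisfies $\int q=0$, $\int|q|\le C\log N$ and $|q(v)|\le\ell/v^2$. So the region $|u-E|>\sqrt\ell$ contributes $O_\prec(\sqrt\ell)$.

For $|u-E|\le\sqrt\ell$, the bracket in \eqref{e.fine} equals
$$s\rho(E)+O_\prec(\sqrt\ell)+\sum_j\Big(\mathbf 1_{y_j\le u}-\mathbf 1_{x_j-s/N\le u}\Big).$$
The first two terms contribute $O_\prec(\sqrt\ell)$, the first one because $\int q=0$. In the sum, only indices with $|\gamma_j-E|\le2\sqrt\ell$ occur. For these, Theorem \ref{t.relax} and \eqref{e.smooth} give $|x_j-s/N-y_j|\prec N^{-1-1/15}$. By rigidity, the sum contributes at most
$$O_\prec(N^{-1-1/15})\sum_j\sup_{|u-y_j|\le1/N}|q(u-E)|\prec N^{-1-1/15}\big(\eta_*^{-1}+N\big)\prec N^{\kappa-1/15}.$$
As $\kappa\le1/100$, this proves \eqref{e.field}. Taking suprema gives \eqref{e.maxcompare}.
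\end{proof}

\section{Tightness for the Gaussian Ensembles}\label{s.Gaussian}
We say that a sequence of Wigner matrices has property $(\star)$ if
$$\Mx_H(I)-\mm_N\ \text{ is tight for every compact interval } I\subset(-2,2)\text{ of positive length.}$$

\begin{proposition}\label{p.Gaussian}
The GOE and the GUE have property $(\star)$.
\end{proposition}

\begin{proof}
Let $x$ be the stationary solution of \eqref{e.DBM}. Fix a window, and let $y$ be its circular flow, with independent initial data and the same Brownian motions. Take a constant time $T\in(0,t_0]$.

By \eqref{e.char}, the characteristics issued from $I_1$ are at a height of order one at time $T$. Hence \eqref{e.fbar}, \eqref{e.source} and \eqref{e.rbound} give, w.o.p.,
$$\sup_{I_1}|\bar f_T|\le C\Big(1+\|\n_0^x\|_*+\|\n_0^y\|_*+\int_0^T\big(\|\n_s^x\|_*+\|\n_s^y\|_*\big)\dd s\Big).$$
The right side has bounded expectation, by \eqref{e.Gnorm} and Lemma \ref{l.circular}.

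Let $H$ be a Gaussian matrix with spectrum $x(T)$. We combine Proposition \ref{p.field} with Lemma \ref{l.reg} for $y$, and with \eqref{e.localglobal} and \eqref{e.circfield}. This gives
\begin{align}
\Mx_H(I_{1/2})&\le\max\Big(0,\sup_\theta\re\sigma\log X_T(\theta)\Big)+\OP,\label{e.upper}\\
\Mx_H(I_1)&\ge\sup_{\theta\in\Theta(I_{1/4})}\re\sigma\log X_T(\theta)-\OP.\label{e.lower}
\end{align}
Since $M/N$ converges to a positive constant, $\mm_M=\mm_N+O(1)$. Any $I$ is covered by the intervals $I_{1/2}$ of finitely many windows. Therefore \eqref{e.upper} and Theorem \ref{t.CMN} show that $\Mx_H(I)\le\mm_N+\OP$.

For the lower bound, note that $\rho$ varies by a factor of at most $5$ on $I_{13}$. So the circle is covered by $k_0$ rotations of the arc $\Theta(I_{1/4})$, where $k_0$ does not depend on the window. By Theorem \ref{t.CMN} and rotation invariance, there is a constant $C_0$ such that
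\begin{equation}\label{e.arc}
\P\Big(\sup_{\Theta(I_{1/4})}\re\sigma\log X_T\ge\mm_M-C_0\Big)\ge\frac1{2k_0}.
\end{equation}
Given $K$, choose $K$ windows whose intervals $I_{13}$ are disjoint and contained in $I$. Couple their circular flows to the same $x$, with independent initial data and a common time $T$. These flows use disjoint sets of Brownian motions, so they are independent. At least one of the events in \eqref{e.arc} thus occurs with probability at least $1-(1-1/(2k_0))^K$. For fixed $K$, the $K$ errors in \eqref{e.lower} are tight. Hence
$$\lim_{R\to\infty}\limsup_{N\to\infty}\P\big(\Mx_H(I)<\mm_N-R\big)\le\Big(1-\frac1{2k_0}\Big)^K.$$
Letting $K\to\infty$ finishes the proof.
\end{proof}

\section{Generalization to Wigner Matrices}\label{s.Wigner}
In this section $e$ runs over the independent real coordinates of $H$, and $\partial_e$ is the corresponding derivative. Suppose that $s$ is added to $h_{ab}$ and $\bar s$ to $h_{ba}$, where $a\ne b$. For small $s$, the field $L_H(z)$ then changes by
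\begin{equation}\label{e.det}
\log\Big((1+sG_{ba})(1+\bar sG_{ab})-|s|^2G_{aa}G_{bb}\Big).
\end{equation}
For a diagonal entry the change is $\log(1+sG_{aa})$. All derivatives below are deterministically bounded by polynomials in $N$ and $\|H\|$. We can therefore take expectations in bounds that hold w.o.p.

\subsection{Coupling of the mesoscopic fields}
The next lemma says that, down to a polynomially small height, the law of the entries affects only finitely many modes of the field.

\begin{lemma}\label{l.coupling}
There is an absolute constant $a\in(0,1/100]$ with the following property. For any Wigner matrices $H$, there is a coupling with $H^{\rm G}$ such that
\begin{equation}\label{e.coupling}
\sup\big\{|L_H(z)-L_{H^{\rm G}}(z)|:\ |z|\le10,\ \im z\ge N^{-a}\big\}=\OP .
\end{equation}
Moreover, $\|\n_H\|_*=\OP$.
\end{lemma}

\begin{proof}
Put $\eta:=N^{-a}$. We write $\delta$ for a quantity of the form $N^{-1/2}\eta^{-C}$, where the absolute constant $C$ may increase from line to line.

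\emph{Step 1.} We remove four modes. Since $\lambda-z=(1+\lambda m+m^2)/m$, for small $m=m(z)$ we have
$$L_H(z)=\sum_{k\ge1}\xi_km^k,\qquad\xi_k:=\frac{2(-1)^{k+1}}k\Big(\tr T_k(H/2)-N\int T_k(u/2)\rho(u)\,\dd u\Big),$$
where $T_k$ is the Chebyshev polynomial. By the moment method, $\xi_1,\dots,\xi_4$ have bounded second moments. Define
$$L^\circ(z):=L_H(z)-\sum_{k\le4}\xi_km(z)^k .$$
When $\|H\|<7/2$, the $\xi_k$ are Cauchy integrals of $L_H$ over the curve $|m|=1/4$, on which \eqref{e.iso} holds. Thus $L^\circ$ is obtained from $L_H$ by a bounded linear operation in the variable $z$, and this operation annihilates $m,m^2,m^3,m^4$.

By \eqref{e.iso}, the expression \eqref{e.det} equals
$$\log(1-|s|^2m^2)+\frac{sG_{ba}+\bar sG_{ab}-|s|^2(G_{aa}G_{bb}-m^2)}{1-|s|^2m^2}+O_\prec(\delta^2),$$
and the error bound also holds for its derivatives in $s$. Consequently, for $1\le j\le4$, the derivative $\partial_e^jL_H$ is a constant multiple of $m^j$ up to $O_\prec(\delta)$. The same is true for diagonal coordinates. It follows that
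\begin{equation}\label{e.small}
\partial_e^jL^\circ\prec\delta,\qquad1\le j\le4 .
\end{equation}
For an off-diagonal coordinate we also have
$$\partial_e^3L_H=6m^2(\omega G_{ba}+\bar\omega G_{ab})+O_\prec(\delta^2),$$
where $\omega=1$ for a real part and $\omega=\ii$ for an imaginary part. Let $c_e$ be bounded deterministic coefficients. For each $a$, apply \eqref{e.iso} to the $a$-th basis vector and the vector formed by the coefficients with $b>a$. Summing over $a$ gives
\begin{equation}\label{e.third}
\sum_{e\text{ off-diagonal}}c_e\,\partial_e^3L^\circ\prec N^{3/2}\delta .
\end{equation}

\emph{Step 2.} We compare smooth functions of $L^\circ$. Take an $\eta^2$-net of the domain in \eqref{e.coupling}. Let $Y\in\R^D$, with $D\le\eta^{-5}$, list the real and imaginary parts of $L^\circ$ on this net. Let $\Psi:\R^D\to[0,1]$ have bounded partial derivatives up to order five.

With $H$ and $H^{\rm G}$ independent, the matrices $H_s:=\sqrt sH+\sqrt{1-s}H^{\rm G}$ are Wigner matrices, uniformly in $s\in[0,1]$. We apply the cumulant expansion (see \cite{PS}) to $\frac{\dd}{\dd s}\E\Psi(Y(H_s))$. The off-diagonal second order terms cancel, and we obtain
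$$\frac{\dd}{\dd s}\E\Psi=\sum_{e\text{ off-diagonal}}\E\Big(\frac{c_e}{N^{3/2}}\partial_e^3\Psi+\frac{c_e'}{N^2}\partial_e^4\Psi\Big)+\sum_{e\text{ diagonal}}\frac{c_e''}N\,\E\,\partial_e^2\Psi+O(\delta),$$
with bounded deterministic coefficients. The remainder involves fifth derivatives in off-diagonal coordinates and third derivatives in diagonal ones. By \eqref{e.det} these are $O_\prec(\eta^{-C})$, uniformly when the coordinate is varied by at most $N^{-1/4}$.

By \eqref{e.small} and the chain rule, $\partial_e^2\Psi$ and $\partial_e^4\Psi$ are $O_\prec(\delta)$, and
$$\partial_e^3\Psi=\nabla\Psi\cdot\partial_e^3Y+O_\prec(\delta^2).$$
The sum of the leading terms is controlled by \eqref{e.third}. Integrating in $s$, we conclude that
$$|\E\Psi(Y(H))-\E\Psi(Y(H^{\rm G}))|\le N^{-1/2}\eta^{-C}\le N^{-1/4},$$
if $a$ is small enough.

\emph{Step 3.} We construct the coupling. For a Borel set $A\subset\R^D$, let $A^r$ be its $r$-neighborhood in the supremum norm. Convolving the indicator of $A^{1/2}$ with a product mollifier gives a function $\Psi$ as above with $\mathbf 1_A\le\Psi\le\mathbf 1_{A^1}$. Hence
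$$\P(Y(H)\in A)\le\P(Y(H^{\rm G})\in A^1)+N^{-1/4}.$$
By Strassen's theorem, the two vectors can be coupled so that their distance is at most $1$ with probability $1-o(1)$. We then sample each matrix from its conditional law given its vector. The $\xi_k$ with $k\le4$ are tight, and $|\partial_zL_H|\prec1/\eta$ by \eqref{e.rig}. This proves \eqref{e.coupling}.

Finally, the Cauchy-Pompeiu formula gives
$$\|\n_H-\n_{H^{\rm G}}\|_*\le C\int_{|z|\le10,\ \im z>0}|L_H-L_{H^{\rm G}}|\,\dd^2z .$$
By \eqref{e.rig}, the strip $\im z<\eta$ contributes $O_\prec(\eta)$. The last claim now follows from \eqref{e.coupling} and \eqref{e.Gnorm}.
\end{proof}

We now fix the parameters
$$T:=N^{-a/2},\qquad\kappa:=a/20 .$$

\begin{proposition}\label{p.divisible}
Let $\tilde H$ be any Wigner matrices, and let $H^{\rm G}$ be independent of $\tilde H$. Then $H':=e^{-T/2}\tilde H+\sqrt{1-e^{-T}}H^{\rm G}$ has property $(\star)$.
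\end{proposition}

\begin{proof}
Couple $\tilde H$ to a Gaussian matrix by Lemma \ref{l.coupling}. Let $x$ and $y$ solve \eqref{e.DBM} from these two spectra, with the same Brownian motions. Then $x(T)$ is distributed as the spectrum of $H'$, and $y(T)$ as that of $H^{\rm G}$.

Fix a window. Since $S_s\prec1$, for $z\in I_1$ we have $\bar f_T(z)=f_0(z_T)+O_\prec(T)$. By \eqref{e.char}, $\im z_T\ge cT\ge N^{-a}$. Therefore \eqref{e.localglobal} and Lemma \ref{l.coupling} give $\sup_{I_1}|\bar f_T|=\OP$.

The matrix $H'$ is itself a Wigner matrix, so $\|\n_{H'}\|_*=\OP$. Propositions \ref{p.field} and \ref{p.Gaussian}, with \eqref{e.localglobal}, now yield
$$\Mx_{H'}(I_{1/2})\le\mm_N+\OP,\qquad\Mx_{H'}(I_1)\ge\mm_N-\OP .$$
Every $I$ is covered by finitely many intervals of the first kind, and contains one of the second kind.
\end{proof}

\subsection{Quantitative Green function comparison}
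The last ingredient is a Lindeberg exchange \cite{TV}, with the fourth moment mismatch tracked as in \cite{Bou,Wang}.

\begin{proposition}\label{p.GFT}
Let $H$ and $H'$ be Wigner matrices. Suppose that the off-diagonal coordinates of $\sqrt NH$ and $\sqrt NH'$ have the same first three moments, and that their fourth moments differ by $O(T)$. Suppose also that the variances of their diagonal entries differ by $O(T)$. If $H'$ has property $(\star)$, then so does $H$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be an $N^{-3}$-net of $I$ with at most $N^4$ points, and define
$$\mathcal M(H):=\frac1{\log N}\log\sum_{E\in\mathcal G}\exp\Big(\log N\cdot\re\sigma L_H(E+\ii\eta_*)\Big).$$
Since $|\partial_zL_H|\le2N/\eta_*$ at height $\eta_*$, we have $|\mathcal M(H)-\Mx_H(I)|\le5$.

Let $\Psi:\R\to[0,1]$ be smooth with bounded derivatives. We replace the coordinates of $H$ by those of $H'$ one at a time. Every intermediate matrix is a Wigner matrix. By \eqref{e.rig} and \eqref{e.det}, it satisfies $\partial_e^jL(E+\ii\eta_*)\prec N^{j\kappa}$ for $1\le j\le5$. This bound is uniform in $E\in I$, and it persists when the coordinate $e$ is varied by at most $N^{-1/4}$. The derivatives of $\mathcal M$ are averages of products of these quantities, multiplied by powers of $\log N$. Therefore
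$$\partial_e^j\Psi(\mathcal M-\mm_N)\prec N^{j\kappa},\qquad1\le j\le5 .$$

Expand around the matrix in which the coordinate $e$ is zero. For any $\ep>0$, an off-diagonal replacement changes the expectation by at most $N^{5\kappa+\ep}(TN^{-2}+N^{-5/2})$. A diagonal replacement changes it by at most $N^{3\kappa+\ep}(TN^{-1}+N^{-3/2})$. Summing over $e$, we get
$$\big|\E\Psi(\mathcal M(H)-\mm_N)-\E\Psi(\mathcal M(H')-\mm_N)\big|\le CN^{5\kappa+\ep}\big(T+N^{-1/2}\big).$$
This tends to zero, because $N^{5\kappa}T=N^{-a/4}$. Taking for $\Psi$ smooth cutoffs of large intervals transfers tightness from $H'$ to $H$.
\end{proof}

\subsection{Proof of Theorem \ref{t.main}}
We first construct a matching matrix. Let $q$ be an off-diagonal real coordinate of $H$, rescaled to have variance one, and put $\mu:=\E q^3$. Let $\tilde q$ equal $q$ with probability $1-T$. With probability $T$, let it be a two-point variable with mean zero, variance one and third moment $\mu(e^{3T/2}-1+T)/T$. This variable is bounded uniformly in $N$. We then have
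$$\E\tilde q^3=e^{3T/2}\mu,\qquad\E\tilde q^4=\E q^4+O(T).$$
Use independent variables of this form for the off-diagonal coordinates of $\tilde H$, and keep the laws of the diagonal entries of $H$. Then $H$ and the matrix $H'$ of Proposition \ref{p.divisible} satisfy the assumptions of Proposition \ref{p.GFT}. Hence $H$ has property $(\star)$.

It remains to return to the real axis. By Lemma \ref{l.coupling}, the error in \eqref{e.localglobal} is tight. By \eqref{e.rig}, Lemma \ref{l.reg} applies w.o.p. to the spectrum of $H$. In every window we thus have
$$\sup_{I_1}\re\sigma L_H\le\Mx_H(I_2)+\OP,\qquad\max\Big(0,\sup_{I_2}\re\sigma L_H\Big)\ge\Mx_H(I_1)-\OP .$$
Covering $I$ by finitely many intervals $I_1$ gives the upper bound. Choosing a window with $I_2\subset I$ gives the lower bound, since $\mm_N\to\infty$. \qed

\begin{proof}[Proof of Corollary \ref{c.rigidity}]
Put $d_k:=NF(\lambda_k)-k$. By rigidity, uniformly for bulk indices,
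$$d_k=N\rho(\gamma_k)(\lambda_k-\gamma_k)+O_\prec(N^{-1}).$$
We have $\n_H(\lambda_k)\le d_k\le\n_H(\lambda_k-)$, and $d_k\le\n_H(u)\le d_{k+1}+1$ for $u\in[\lambda_k,\lambda_{k+1})$. Fix compact intervals $I'\subset I\subset I''\subset(-2,2)$ of positive length, each contained in the interior of the next. For either sign, w.o.p.
$$\sup_{I'}(\pm\n_H)-1\le\max_{k:\,\gamma_k\in I}(\pm d_k)\le\sup_{I''}(\pm\n_H).$$
Theorem \ref{t.main} for $I'$ and $I''$ gives the two signed statements, and together they give the statement for the absolute value.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AGZ} G.~W. Anderson, A.~Guionnet and O.~Zeitouni. \emph{An introduction to random matrices}. Cambridge University Press, 2010.
\bibitem{ABB} L.-P. Arguin, D.~Belius and P.~Bourgade. Maximum of the characteristic polynomial of random unitary matrices. \emph{Comm. Math. Phys.} 349, 2017.
\bibitem{AZ} F.~Augeri and O.~Zeitouni. Maximum of the characteristic polynomial of random Jacobi matrices. Preprint.
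\bibitem{BFG} F.~Bekerman, A.~Figalli and A.~Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.} 338, 2015.
\bibitem{BGK} F.~Benaych-Georges and A.~Knowles. Lectures on the local semicircle law for Wigner matrices. arXiv:1601.04055.
\bibitem{Bou} P.~Bourgade. Extreme gaps between eigenvalues of Wigner matrices. \emph{J. Eur. Math. Soc.} 24, 2022.
\bibitem{BEYY} P.~Bourgade, L.~Erd\H{o}s, H.-T. Yau and J.~Yin. Fixed energy universality for generalized Wigner matrices. \emph{Comm. Pure Appl. Math.} 69, 2016.
\bibitem{BLZ} P.~Bourgade, P.~Lopatto and O.~Zeitouni. Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. \emph{Geom. Funct. Anal.} 35, 2025.
\bibitem{CL} E.~C\'epa and D.~L\'epingle. Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited. \emph{ESAIM Probab. Stat.} 5, 2001.
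\bibitem{CMN} R.~Chhaibi, T.~Madaule and J.~Najnudel. On the maximum of the C$\beta$E field. \emph{Duke Math. J.} 167, 2018.
\bibitem{CFLW} T.~Claeys, B.~Fahs, G.~Lambert and C.~Webb. How much can the eigenvalues of a random Hermitian matrix fluctuate? \emph{Duke Math. J.} 170, 2021.
\bibitem{ESY} L.~Erd\H{o}s, B.~Schlein and H.-T. Yau. Universality of random matrices and local relaxation flow. \emph{Invent. Math.} 185, 2011.
\bibitem{EYY} L.~Erd\H{o}s, H.-T. Yau and J.~Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{FHK} Y.~V. Fyodorov, G.~A. Hiary and J.~P. Keating. Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. \emph{Phys. Rev. Lett.} 108, 2012.
\bibitem{FS} Y.~V. Fyodorov and N.~J. Simm. On the distribution of the maximum value of the characteristic polynomial of GUE random matrices. \emph{Nonlinearity} 29, 2016.
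\bibitem{HKR} Y.~He, A.~Knowles and R.~Rosenthal. Isotropic self-consistent equations for mean-field random matrices. \emph{Probab. Theory Related Fields} 171, 2018.
\bibitem{KS} J.~P. Keating and N.~C. Snaith. Random matrix theory and $\zeta(1/2+it)$. \emph{Comm. Math. Phys.} 214, 2000.
\bibitem{KY} A.~Knowles and J.~Yin. The isotropic semicircle law and deformation of Wigner matrices. \emph{Comm. Pure Appl. Math.} 66, 2013.
\bibitem{LNPZ} G.~Lambert, J.~Najnudel, E.~Paquette and O.~Zeitouni. The mass of the critical C$\beta$E chaos. arXiv:2611.38764.
\bibitem{LP} G.~Lambert and E.~Paquette. The law of large numbers for the maximum of almost Gaussian log-correlated fields coming from random matrices. \emph{Probab. Theory Related Fields} 173, 2019.
\bibitem{LLM} B.~Landon, P.~Lopatto and J.~Marcinek. Comparison theorem for some extremal eigenvalue statistics. \emph{Ann. Probab.} 48, 2020.
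\bibitem{LSY} B.~Landon, P.~Sosoe and H.-T. Yau. Fixed energy universality of Dyson Brownian motion. \emph{Adv. Math.} 346, 2019.
\bibitem{Meh} M.~L. Mehta. \emph{Random matrices}. Third edition, Elsevier, 2004.
\bibitem{PZ1} E.~Paquette and O.~Zeitouni. The maximum of the CUE field. \emph{Int. Math. Res. Not.}, 2018.
\bibitem{PZ2} E.~Paquette and O.~Zeitouni. The extremal landscape for the C$\beta$E ensemble. \emph{Forum Math. Sigma} 13, 2025.
\bibitem{PS} L.~Pastur and M.~Shcherbina. \emph{Eigenvalue distribution of large random matrices}. American Mathematical Society, 2011.
\bibitem{Shc} M.~Shcherbina. Change of variables as a method to study general $\beta$-models: bulk universality. \emph{J. Math. Phys.} 55, 2014.
\bibitem{TV} T.~Tao and V.~Vu. Random matrices: universality of local eigenvalue statistics. \emph{Acta Math.} 206, 2011.
\bibitem{Wang} H.~Wang. Quantitative universality for the largest eigenvalue of sample covariance matrices. arXiv:1912.05473.
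\end{thebibliography}

\end{document}
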